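\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\normm}[1]{{\vert\kern-0.25ex\vert\kern-0.25ex\vert #1
  \vert\kern-0.25ex\vert\kern-0.25ex\vert}}
\newcommand{\step}[1]{\smallskip\noindent\underline{\it #1}.}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
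\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The hydrostatic limit in Sobolev spaces]
{The hydrostatic limit of the Navier--Stokes equations over a no-slip wall
in Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{hydrostatic limit, no-slip condition, Sobolev stability,
Rayleigh equation}
\subjclass[2020]{35Q30, 76D10, 76E05}

\begin{abstract}
We justify the hydrostatic approximation of the two-dimensional Navier--Stokes
equations in a thin layer with a no-slip bottom and a stress-free lid or,
equivalently, for symmetric flows in a no-slip channel. The data are large,
have finite Sobolev regularity, and need not be convex. The error is of the
order of the squared aspect ratio for as long as the hydrostatic flow is
regular and its profiles are monotone and stable in the sense of Rayleigh.
Earlier results with a no-slip wall required analytic data, or convex data of
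Gevrey class $\frac32$.
\end{abstract}

\maketitle

\section{Introduction and main results}

In the domain $\Omega=\T\times(0,1)$, where $\T=\R/2\pi\mathbb Z$, we consider
the anisotropic Navier--Stokes system
\begin{equation}\label{NS}
\left\{
\begin{aligned}
&(\pa_t+u^\eps\pa_x+v^\eps\pa_y-\eps^2\pa_x^2-\pa_y^2)u^\eps+\pa_xp^\eps=G,\\
&\eps^2(\pa_t+u^\eps\pa_x+v^\eps\pa_y-\eps^2\pa_x^2-\pa_y^2)v^\eps
 +\pa_yp^\eps=0,\\
&\pa_xu^\eps+\pa_yv^\eps=0,\\
&(u^\eps,v^\eps)|_{y=0}=(\pa_yu^\eps,v^\eps)|_{y=1}=0,\qquad
 (u^\eps,v^\eps)|_{t=0}=(u_0^\eps,v_0^\eps).
\end{aligned}
\right.
\end{equation}
Here $(u^\eps,v^\eps)$ is the velocity and $p^\eps$ is the periodic part of
the pressure. The constant $G\in\R$, which may be zero, is the mean pressure
drop.

System \eqref{NS} describes a fluid of viscosity $\eps^2$ in the layer
$0<Y<\eps$, once its velocity is written as
$(u^\eps,\eps v^\eps)(t,x,Y/\eps)$. The Reynolds number based on the depth is
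$\eps^{-1}$. Reflection across $y=1$, with $u^\eps$ even and $v^\eps$ odd,
identifies the solutions of \eqref{NS} with the symmetric flows in the channel
$0<y<2$ with two no-slip walls. Setting $\eps=0$ gives the hydrostatic
Navier--Stokes system
\begin{equation}\label{HNS}
\left\{
\begin{aligned}
&\pa_tu+u\pa_xu+v\pa_yu-\pa_y^2u+\pa_xp=G,\qquad \pa_yp=0,\\
&\pa_xu+\pa_yv=0,\\
&(u,v)|_{y=0}=(\pa_yu,v)|_{y=1}=0,\qquad u|_{t=0}=u_0.
\end{aligned}
\right.
\end{equation}

Our purpose is to show that \eqref{HNS} approximates \eqref{NS} for data of
finite regularity. The obstacle is the term $v\pa_yu$, which loses one
tangential derivative. Without viscosity, convexity of the profiles removes
this loss, and the hydrostatic limit holds in Sobolev spaces
\cite{Grenier,Brenier,MW}. The cancellation behind these results is destroyed
by the vorticity produced at a no-slip wall.

For the channel with two no-slip walls, Renardy \cite{Renardy} showed that
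inviscid instabilities make the hydrostatic equations ill-posed for general
Sobolev data. Paicu, Zhang and Zhang \cite{PZZ} justified the limit for small
analytic data. G\'erard-Varet, Masmoudi and Vicol \cite{GMV} solved the limit
system for convex data of Gevrey class $\frac98$, and Wang, Wang and Zhang
\cite{WWZ} proved convergence in that class. The question of a Sobolev theory
was raised in \cite{GMV}, where the index $\frac32$ was conjectured to be the
best possible, by analogy with Tollmien--Schlichting waves \cite{GGN}. This
index was reached by G\'erard-Varet, Iyer and Maekawa \cite{GIM} for the limit
system, and by Wang and Wang \cite{WW} for the convergence, again for convex
data and short times. Li and Xu \cite{LX} recently adapted the method to convex
data of class $\frac76$ for the hydrostatic MHD-wave system, which reduces to
the hydrostatic Navier--Stokes equations when the magnetic field vanishes. To
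our knowledge, no justification in finite regularity was available in the
presence of a no-slip wall.

For \eqref{NS} we remove both the Gevrey regularity and the convexity. What
remains is a classical stability condition, imposed on each vertical profile
separately.

\begin{definition}\label{def:stable}
A real function $U\in W^{3,\infty}(0,1)$ is a \emph{stable profile} if
\begin{enumerate}
\item[(S1)] $U(0)=0$, $U'>0$ on $[0,1)$, $U'(1)=0$ and $U''(1)<0$;
\item[(S2)] for every $y_*\in[0,1)$ with $U''(y_*)=0$ and every nonzero
$f\in H_0^1(0,1)$,
\[
\int_0^1\Big(|f'|^2+\frac{U''}{U-U(y_*)}|f|^2\Big)dy>0 .
\]
\end{enumerate}
\end{definition}

We write $H^{m,l}=H^m(\T_x;H^l(0,1))$, and we denote by $\cX_T$ the space with
norm
\[
\norm{u}_{\cX_T}=\norm{u}_{L^\infty(0,T;H^{6,4})}
+\norm{\pa_tu}_{L^\infty(0,T;H^{6,3})}.
\]
Note that $H^{1,1}\subset L^\infty(\Omega)$. Our main result is the following.

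\begin{theorem}[Hydrostatic limit]\label{thm:limit}
Let $T>0$ be arbitrary. Let $u\in\cX_T$ solve \eqref{HNS}, with initial
velocity $(u_0,v_0)$, and assume that $u(t,x,\cdot)$ is a stable profile for
all $(t,x)\in[0,T]\times\T$. Then there are $c_0,C_0>0$ with the following
property. Let $0<\eps\le c_0$, and let $(u_0^\eps,v_0^\eps)\in H^1(\Omega)$ be
divergence free, with $u_0^\eps|_{y=0}=v_0^\eps|_{y=0,1}=0$ and
\[
d_\eps\stackrel{\rm def}{=}
\norm{\pa_y(u_0^\eps-u_0)-\eps^2\pa_x(v_0^\eps-v_0)}_{H^{3,0}}\le c_0\eps .
\]
Then the solution of \eqref{NS} satisfies
\begin{equation}\label{rate}
\sup_{0\le t\le T}\norm{(u^\eps-u,\ v^\eps-v)}_{H^{1,1}}
\le C_0(\eps^2+d_\eps).
\end{equation}
\end{theorem}

Solutions of this kind exist for Sobolev data. To state the compatibility
conditions, let $\mathbb P$ be the orthogonal projection of $L^2(\Omega)$ onto
$\{g:\pa_x\int_0^1g\,dy=0\}$. Then \eqref{HNS} reads
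\[
\pa_tu=\mathcal N(u)\stackrel{\rm def}{=}
\mathbb P\Big(\pa_y^2u-u\pa_xu+\pa_yu\int_0^y\pa_xu\,dy'\Big)+G .
\]
We call $u_0=\mathbb Pu_0$ \emph{compatible} if $u_0$, $u_1=\mathcal N(u_0)$
and $u_2=\mathcal N'(u_0)u_1$ satisfy $u_j|_{y=0}=\pa_yu_j|_{y=1}=0$.

\begin{theorem}[Sobolev data]\label{thm:exist}
Let $u_0\in H^{16,8}$ be compatible, and assume that $u_0(x,\cdot)$ is a
stable profile for every $x\in\T$. Then, for some $T>0$, system \eqref{HNS}
has a unique solution $u\in\cX_T$, and all its profiles are stable.
Consequently the solutions of \eqref{NS} with the same initial velocity
satisfy, for small $\eps$,
\[
\norm{(u^\eps-u,\ v^\eps-v)}_{L^\infty((0,T)\times\Omega)}\le C\eps^2 .
\]
\end{theorem}

\begin{remark}
Every profile with $U(0)=U'(1)=0$ and $U''<0$ is stable. Convex profiles are
covered through the symmetry $(x,u,G)\mapsto(-x,-u,-G)$. Since
$\pa_y^2u|_{y=0}$ has mean $-G$, either case requires $G\neq0$. Inflection
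points and adverse pressure gradients are also allowed, as small perturbations
of $\sin(\pi y/2)$ show.

Condition (S2) belongs to the classical theory of the Rayleigh equation
\cite{RS,Lin}. If it fails, that equation has a neutral mode of speed
$U(y_*)$, and such modes mark the onset of inviscid instability. If it holds,
there is no unstable mode at any wave number (Lemma \ref{lem:inverse}). We do
not prove a converse to Theorem \ref{thm:limit}.
\end{remark}

\begin{remark}
The Tollmien--Schlichting waves of \cite{GGN} do not contradict
\eqref{rate}. In the channel $0<y<2$ they arise from the neutral long wave
whose stream function is $U$ itself. This function does not vanish at $y=1$,
so the waves break the symmetry and are absent from \eqref{NS}. Because of
them, we do not expect Theorem \ref{thm:limit} to extend to non-symmetric
perturbations between two walls at rest.
\end{remark}

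\begin{remark}
The Sobolev exponents have not been optimized. Compatible data are easy to
produce. Take $u_0$ satisfying the boundary conditions, independent of $x$ and
quadratic in $y$ near $y=0,1$, with $\pa_y^2u_0=-G$ near $y=0$. Suppose that
the integrals in $y$ of $u_0$, $u_0^2$, $u_0^3$ and $(\pa_yu_0)^2$ do not
depend on $x$. Then $\mathbb P$ acts trivially in the definitions of $u_1$ and
$u_2$, and $u_0$ is compatible. These are four scalar constraints on each
profile, and they force no additional regularity in $x$.
\end{remark}

The proof shows that the linearized equations gain half a tangential
derivative, uniformly in $\eps$. This gain takes over the role of the
shrinking Gevrey radius. The splitting into a slip flow and a boundary
corrector is taken from \cite{CLWZ,GMM,WW,LX}, and the corrector relies on
Romanov's bounds for the Airy function \cite{Romanov,CLWZ}. For
\emph{parallel} strictly monotone flows between no-slip walls, linear
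stability at high Reynolds number was proved in \cite{AH1,CWZ,AH2}, in the
last paper under condition (S2). Our flows depend on $(t,x)$, have a critical
point on the lid, and must be controlled at all wavelengths at once. The
compactness argument for the Rayleigh operator is in the spirit of
\cite{WZZ}. A pointwise stability condition on frozen profiles was used by
Han-Kwan and Rousset \cite{HR} for the quasineutral limit.

Section \ref{sec:pri} contains the statement of the \emph{a priori} estimate.
Its proof occupies Sections \ref{sec:ray}--\ref{sec:bl}, and the two theorems
are deduced from it in Section \ref{sec:proof}.

\section{The \emph{a priori} estimate}\label{sec:pri}

\subsection{Notations and norms}
Throughout, $0<\eps\le1$ and
\[
\nabla=(\eps\pa_x,\pa_y),\qquad \dv=\nabla\cdot{},\qquad
\Delta=\eps^2\pa_x^2+\pa_y^2,\qquad J(f,g)=f_yg_x-f_xg_y .
\]
The norm of $H^{m,0}$ is written $\norm\cdot_m$, that of $L^2(0,T;H^{m,0})$ is
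written $\norm\cdot_{m,T}$, and $\norm\cdot=\norm\cdot_0$. The operator
$\Delta^{-1}$ carries Dirichlet conditions, and
$\norm F_*=\norm{\nabla\Delta^{-1}F}$ is the norm dual to $\norm{\nabla\cdot}$
on $H_0^1$. By duality and Hardy's inequality,
\begin{equation}\label{hardy}
\norm{\dv f}_*\le\norm f,\qquad \norm F_*\le2\norm{yF}.
\end{equation}
Constants in $\lesssim$ and $\approx$ never depend on $\eps$. In Sections
\ref{sec:pri}--\ref{sec:bl} they are also independent of the parameter
$\lambda\ge1$ in the multiplier
\[
\Lambda=\lambda+|D_x|+\eps^2D_x^2 .
\]
We have
$\norm{\Lambda^sg}\approx\lambda^s\norm g+\norm g_s+\eps^{2s}\norm g_{2s}$.
Interpolation therefore gives the following rule, also for Hilbert-valued
functions of $x$:
\begin{equation}\label{rule}
\begin{gathered}
\text{a linear operator which is bounded on $L^2_x$ and on $H^1_x$}\\
\text{is bounded in the norms $\norm{\Lambda^s\cdot}$, $0\le s\le\tfrac12$.}
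\end{gathered}
\end{equation}

We use stream functions, $(u,v)=(\psi_y,-\psi_x)$, in the space
\[
\cV=\{\xi\in H^2(\Omega):\ \xi=\xi_y=0\text{ at }y=0,\
\xi_x=0\text{ at }y=1\}.
\]
Fourier series in $x$ show that
$\norm\xi+\norm{\nabla\xi}+\norm{\nabla^2\xi}\lesssim\norm{\Delta\xi}$ on
$\cV$ and on $H^2\cap H_0^1$. For vector fields we write $f\equiv g$ if
$(f-g,\nabla\xi)_{L^2}=0$ for all $\xi\in\cV$. This eliminates the pressure,
and \eqref{NS} becomes
\begin{equation}\label{NSpsi}
(\pa_t-\Delta)\nabla\psi^\eps+J(\psi^\eps,\nabla\psi^\eps)\equiv(0,G).
\end{equation}

A \emph{strong solution} of such an equation is a function
$\phi\in L^2(0,T;H^3\cap\cV)$ with $\phi_t\in L^2(0,T;H^1)$ and
$\Delta\phi|_{y=1}=0$. For fixed $\eps$ we use the classical two-dimensional
theory \cite{Temam}, which applies after reflection and is unaffected by
linear terms of lower order. It gives a unique global strong solution for data
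in $\cV$ and forces in $L^2$. By difference quotients, the equations may be
differentiated in $x$ and $t$ as often as the data allow.

If $(\pa_t-\Delta)\nabla\phi\equiv f$, then testing with $\phi_t$ and with
$\phi$ gives
\begin{align}
\sup_{[0,T]}\norm{\Delta\phi}_m+\norm{\nabla\phi_t}_{m,T}
&\lesssim\norm{\Delta\phi(0)}_m+\norm f_{m,T},\label{St1}\\
\norm{\Delta\phi}_{m,T}^2
&\lesssim\norm f_{m-1,T}\norm{\nabla\phi}_{m+1,T}
\qquad\text{if }\phi(0)=0.\label{St0}
\end{align}

\subsection{Statement of the \emph{a priori} estimate}
A \emph{stable family} is a set $\cK$ of stable profiles which is compact in
$C^2[0,1]$ and bounded in $W^{3,\infty}$. The quotient $U'(y)/(1-y)$ is the
mean of $-U''$ over $[y,1]$. It is thus continuous and positive on
$\cK\times[0,1]$, and
\begin{equation}\label{shape}
U'(y)\approx1-y,\qquad U(1)-U(y)\approx(1-y)^2\qquad(U\in\cK).
\end{equation}

A \emph{background} is a function $\Psi:[0,T]\to\cV$ such that $U=\Psi_y$
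satisfies $\norm U_{\cX_T}\le M$ and all the profiles $U(t,x,\cdot)$ lie in a
stable family $\cK$. It need not solve any equation. We put
\[
V=-\Psi_x,\qquad a=-U_{yy},\qquad
B(\Psi,\phi)=J(\Psi,\nabla\phi)+J(\phi,\nabla\Psi).
\]
The linearization of \eqref{NSpsi} at $\Psi$ is
\begin{equation}\label{lin}
(\pa_t-\Delta)\nabla\phi+B(\Psi,\phi)\equiv f .
\end{equation}

\begin{theorem}[\emph{A priori} estimate]\label{thm:pri}
There are $\lambda_0$ and $C$, depending only on $\cK$ and $M$, with the
following property. Let $\phi$ be a strong solution of \eqref{lin} with
$\phi|_{t=0}=0$ and $\phi|_{y=1}=0$. Then, for all $\lambda\ge\lambda_0$ and
$0<\eps\le1$,
\begin{equation}\label{est:pri}
\sup_{[0,T]}\norm{e^{-\lambda t}\nabla\phi}
+\norm{e^{-\lambda t}\Lambda^{\frac12}\nabla\phi}_{0,T}
+\norm{e^{-\lambda t}\Delta\phi}_{0,T}\le C\norm{e^{-\lambda t}f}_{0,T}.
\end{equation}
\end{theorem}

Up to harmless terms, the divergence of \eqref{lin} is an equation for
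$e^{-\lambda t}\phi$ governed by the operator
\begin{equation}\label{def:L}
\cL\phi=(\lambda+\pa_t+U\pa_x+V\pa_y-\Delta)\Delta\phi+a\phi_x .
\end{equation}
We shall invert $\cL$ in the form $\phi_s+\phi_b$. The vorticity of $\phi_s$
vanishes at the wall, and the boundary layer $\phi_b$ cancels the slip
velocity of $\phi_s$. The layer requires $\frac13$ of a tangential derivative
of the slip velocity, while the estimate on $\phi_s$ supplies $\frac38$.

\section{Estimates on the Rayleigh operator}\label{sec:ray}

In this section the functions are complex and depend only on $y$. We fix a
stable family $\cK$, take $U\in\cK$ and put $a=-U''$. The notations $\nabla$,
$\Delta$ and $\norm\cdot_*$ are used with $\eps\pa_x$ replaced by $i\alpha$,
where $\alpha\ge0$. All constants depend only on $\cK$. In particular they are
uniform in $\alpha$ and in $c\in\mathbb C\setminus\R$. By conjugation we may
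assume in the proofs that $\im c>0$.

\begin{lemma}\label{lem:form}
For $f,g\in H_0^1(0,1)$,
\begin{equation}\label{form}
\Big|\int_0^1\frac{fg}{U-c}\,dy\Big|\lesssim\norm{f'}\norm{g'},\qquad
|\im c|\,\Big\Vert\frac f{U-c}\Big\Vert^2\lesssim\norm{f'}^2 .
\end{equation}
\end{lemma}

\begin{proof}
The second bound follows from the first by taking $g=\bar f$ and the imaginary
part. Normalize $\norm{f'}=\norm{g'}=1$. Put $q=U(1)-U$ and $\zeta=U(1)-c$, so
that $U-c=\zeta-q$. Outside the interval $I=\{|\zeta|/2\le q\le2|\zeta|\}$ we
have $|U-c|\ge q/2\gtrsim(1-y)^2$, and Hardy's inequality applies.

On $I$ we have $U'\approx1-y\approx d$, where $d=|\zeta|^{1/2}$. Since
$|f|,|g|\le(1-y)^{1/2}$, the function $F=fg/U'$ satisfies $|F|\lesssim1$ and
$\norm{F'}_{L^2(I)}\lesssim d^{-1/2}$. The function
$\ell=\log((U-c)/|\zeta|)$ satisfies
$|\ell|\lesssim1+\big|\log|1-q/|\zeta||\big|$ on $I$, whence
$\norm\ell_{L^2(I)}\lesssim d^{1/2}$. The integral over $I$ is
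$\int_IF\ell'$, and we integrate by parts. At each endpoint of $I$, either
$\ell$ is bounded, or $y=0$ and $F=0$.
\end{proof}

For a real $C^2$ function $Z$ without zeros on an interval we have the identity
\begin{equation}\label{ground}
\int\Big(|f'|^2+\frac{Z''}Z|f|^2\Big)
=\int\Big|f'-\frac{Z'}Zf\Big|^2+\Big[\frac{Z'}Z|f|^2\Big].
\end{equation}
It has the following consequence. If $c$ is \emph{real}, and if a nonzero
$f\in H_0^1(0,1)$ vanishes wherever $U=c$, then
\begin{equation}\label{strict}
\int_0^1\frac{a|f|^2}{U-c}\,dy<\norm{f'}^2 .
\end{equation}
To see this, apply \eqref{ground} with $Z=U-c$ on each component of
$\{U\ne c\}$. The boundary terms vanish, because
$|Z'/Z|=O(|y-y_c|^{-1})$ and $|f|^2=o(|y-y_c|)$ near a zero $y_c$ of $Z$.
Equality would make $f$ a multiple of $Z$ on each component. But each
component has an endpoint at which $f=0$ and $Z\ne0$.

\begin{lemma}\label{lem:inverse}
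For $\phi\in H_0^1(0,1)$,
\begin{equation}\label{inverse}
\norm{\nabla\phi}\lesssim\Big\Vert\Delta\phi+\frac{a\phi}{U-c}\Big\Vert_* .
\end{equation}
\end{lemma}

\begin{proof}
We first claim that there is $c_1>0$ such that
\begin{equation}\label{coercive}
\Big|\norm{\nabla\phi}^2-\int_0^1\frac{a|\phi|^2}{U-c}\,dy\Big|
\ge c_1\norm{\nabla\phi}^2\qquad\text{if }0<\im c\le c_1 .
\end{equation}
If not, there are $U_n\in\cK$, numbers $c_n$ with $\im c_n\downarrow0$, and
$\phi_n\in H^1_0$ such that
\[
\norm{\phi_n'}\le1,\qquad
P_n=\int_0^1\frac{a_n|\phi_n|^2}{U_n-c_n}\,dy\longrightarrow1 .
\]
The $c_n$ are then bounded. Along a subsequence, $c_n\to c\in\R$,
$U_n\to U\in\cK$ in $C^2$, and $\phi_n\to\phi$ weakly in $H^1$ and uniformly.

\step{The case $c\ne U(1)$}
If $c\notin[0,U(1)]$, we pass to the limit and contradict \eqref{strict}.
Otherwise $c=U(y_c)$ with $0\le y_c<1$. Fix $y_1\in(y_c,1)$. On $[0,y_1]$ the
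functions $F_n=a_n|\phi_n|^2/U_n'$ converge weakly in $H^1$ to
$F=a|\phi|^2/U'$, and
\[
\log(U_n-c_n)\to\log|U-c|-i\pi\mathbf 1_{y<y_c}\quad\text{in }L^2 .
\]
We write the integrand as $F_n\,\pa_y\log(U_n-c_n)$ and integrate by parts.
This gives $\im P_n\to\pi F(y_c)$, hence $F(y_c)=0$. The same computation then
yields
\[
\int_0^1\frac{a|\phi|^2}{U-c}\,dy=1\ge\norm{\phi'}^2,
\]
with an absolutely convergent integral. If $\phi(y_c)=0$, this contradicts
\eqref{strict}. If $a(y_c)=0$, it contradicts (S2).

\step{The case $c=U(1)$}
Let $d_n=|U_n(1)-c_n|^{1/2}$ and
$f_n(\sigma)=d_n^{-1/2}\phi_n(1-d_n\sigma)$. Along a subsequence, $f_n\to f$
weakly in $H^1_{\rm loc}[0,\infty)$, and in $C^2_{\rm loc}$
\[
d_n^{-2}(U_n-c_n)(1-d_n\sigma)\to Z(\sigma)=\zeta_*-\tfrac12a(1)\sigma^2,
\qquad|\zeta_*|=1 .
\]
Split $(0,1)$ into the regions $1-y<Rd_n$, $Rd_n\le1-y\le r$ and $1-y>r$, with
$R$ large and $r$ small. Lower semicontinuity on the first and third regions
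gives
\begin{equation}\label{two}
\norm{f'}_{L^2(0,\infty)}^2+\norm{\phi'}^2\le1 .
\end{equation}

On the first two regions $a_n>0$, so the integrand of $P_n$ has nonnegative
imaginary part. On the third it converges uniformly to a real function. Hence
the imaginary part of the integral over the first region tends to zero. If
$\zeta_*\notin\R$, this forces $f=0$. If $\zeta_*=1$, it forces $f$ to vanish
at the zero of $Z$, as in the previous case. If $\zeta_*=-1$, then $Z$ has no
zero.

On the second region the real part of the integrand is nonpositive. Letting
$n\to\infty$, and then $R\to\infty$ and $r\to0$, we find
\[
1\le\int_0^\infty\frac{-Z''|f|^2}Z\,d\sigma
+\int_0^1\frac{a|\phi|^2}{U-c}\,dy .
\]
By \eqref{strict}, the second term is less than $\norm{\phi'}^2$ unless
$\phi=0$. By \eqref{ground}, the first is less than $\norm{f'}^2$ unless
$f=0$; here we use $f(0)=0\ne Z(0)$, $|f|^2=o(\sigma)$ at infinity, and
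$Z'\notin L^2$. This contradicts \eqref{two}, and \eqref{coercive} is proved.

\step{Conclusion}
Inequality \eqref{coercive} implies \eqref{inverse} for $\im c\le c_1$.
Estimate \eqref{inverse} is also clear if $|c|$ is large, or if $\im c\ge c_1$
and $\alpha$ is large. The remaining triples $(U,c,\alpha)$ lie in a compact
set, on which the operator is a norm-continuous compact perturbation of
$\Delta$. It therefore suffices to prove injectivity.

Let $D(c,\alpha)$ be the value at $y=1$ of the solution of
$\Delta\phi+a\phi/(U-c)=0$ with $\phi(0)=0$ and $\phi'(0)=1$. It is
holomorphic in $\im c>0$ and continuous in $\alpha$. Its zeros stay in a fixed
compact subset of the open half-plane, and there are none for large $\alpha$.
By the argument principle there are none for any $\alpha\ge0$.
\end{proof}

In the next lemma, the first estimate is the source of the half derivative,
and the second controls the production of enstrophy.

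\begin{lemma}\label{lem:frozen}
Suppose that $\phi$, $\omega=\Delta\phi$ and $\theta$ belong to $H_0^1(0,1)$,
and that
\begin{equation}\label{ray}
(U-c)\omega+a\phi=R+\theta .
\end{equation}
Then, for every $\delta>0$,
\begin{align}
\norm{\nabla\phi}^2&\lesssim\norm R_*\norm{\nabla\omega}
+\norm{\nabla\theta}^2,\label{half}\\
\Big|\im\int_0^1a\phi\bar\omega\,dy\Big|&\le\delta\norm{\nabla\phi}^2
+C_\delta\big(\norm R_*^2+\norm{\nabla\theta}^2\big).\label{stress}
\end{align}
\end{lemma}

\begin{proof}
\step{Proof of \eqref{half}}
Let $N>0$ be arbitrary, let $\zeta=U(1)-c$, and set
\[
d=\max\{|\zeta|^{1/2},N^{-1/4}\},\qquad\eta=(d^2/N)^{1/3},\qquad
z=U-c,\qquad z_\kappa=z-i\kappa\eta,
\]
where $0<\kappa\le1$. Then $N^{-1/2}\le\eta\le d^2$ and
$|z_\kappa|\ge\max\{|z|,\kappa\eta\}$. By \eqref{shape} we have
$U'\lesssim d+|z|^{1/2}$. Together with \eqref{form}, this gives for
$f\in H_0^1$
\begin{equation}\label{zk}
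\begin{gathered}
\frac{U'}{|z_\kappa|}\lesssim\frac d{\kappa\eta},\qquad
\norm{f/z_\kappa}\lesssim(\kappa\eta)^{-\frac12}\norm{f'},\\
\norm{\nabla(f/z_\kappa)}\lesssim d(\kappa\eta)^{-\frac32}\norm{\nabla f}
=\kappa^{-\frac32}N^{\frac12}\norm{\nabla f}.
\end{gathered}
\end{equation}

The set $S=\{|z|<\eta\}$ is an interval, and $|S|\lesssim\eta/d$. Indeed, if
$|\zeta|>2\eta$, then $d^2=|\zeta|$ and $U'\gtrsim d$ on $S$. Otherwise
$d^2\le2\eta$, and $(1-y)^2\lesssim\eta$ on $S$. We extend $\omega$ by zero
and compare it on $S$ with its translate by $|S|$. Since $\eta^3/d^2=N^{-1}$,
we obtain
\begin{equation}\label{gap}
\eta\norm\omega^2\lesssim\eta\int_{(0,1)\setminus S}|\omega|^2dy
+N^{-1}\norm{\omega'}^2 .
\end{equation}

The function $\re(z/z_1)$ is nonnegative, and it is at least $\frac14$ outside
$S$. Multiply \eqref{ray} by $\eta\bar\omega/z_1$ and take the real part. With
the first line of \eqref{zk} and $d/\eta=(N\eta)^{1/2}$, we get
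\[
\eta\int_{(0,1)\setminus S}|\omega|^2dy\lesssim
\norm R_*\big(\norm{\nabla\omega}+(N\eta)^{\frac12}\norm\omega\big)
+\eta^{\frac12}\norm\omega\,\norm{(\theta-a\phi)'} .
\]
Combined with \eqref{gap}, this yields
\begin{equation}\label{omega}
\eta\norm\omega^2\lesssim N\norm R_*^2+N^{-1}\norm{\nabla\omega}^2
+\norm{\theta'}^2+\norm{\phi'}^2 .
\end{equation}

On the other hand, \eqref{ray} can be written as
\[
\Delta\phi+\frac{a\phi}{z_\kappa}
=\frac{R+\theta-i\kappa\eta\omega}{z_\kappa}.
\]
We apply Lemma \ref{lem:inverse} at $c+i\kappa\eta$, and bound the right-hand
side by duality using \eqref{form} and \eqref{zk}:
\[
\norm{\nabla\phi}^2\lesssim\kappa^{-3}N\norm R_*^2+\norm{\theta'}^2
+\kappa\eta\norm\omega^2 .
\]
Now insert \eqref{omega}, fix $\kappa$ small enough to absorb
$\norm{\phi'}^2$, and optimize in $N$.

\step{Proof of \eqref{stress}}
Put $R_1=R+\theta$, so that $\norm{R_1}_*\lesssim\norm R_*+\norm{\theta'}$.
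Let $U(y_c)$ be the point of $[0,U(1)]$ nearest to $\re c$. Then
$|U-c|\gtrsim|y-y_c|^2$. For $r>0$ let $I=\{|y-y_c|<r\}$ and
$b(y)=\int_{y_c}^ya'\mathbf 1_{I^c}$. An integration by parts gives
\[
\Big|\im\int_0^1(a-b)\phi\bar\omega\Big|
=\Big|\im\int_Ia'\phi\bar\phi'\Big|\lesssim r^{\frac12}\norm{\phi'}^2 .
\]
Fix $r$ so that this is at most $\frac\delta2\norm{\phi'}^2$. Since $b=0$ on
$I$, the function $b/(U-c)$ is bounded in $W^{1,\infty}$ by a constant $C_r$.
Substituting $\omega=(R_1-a\phi)/(U-c)$, we find
\[
\Big|\im\int_0^1b\phi\bar\omega\Big|
\le C_r\norm{R_1}_*\norm{\nabla\phi}+C_r(\im c)\norm{\nabla\phi}^2 .
\]
This proves \eqref{stress} when $C_r\im c\le\delta/4$. In the opposite case,
Lemma \ref{lem:inverse} gives $\norm{\nabla\phi}\le C_\delta\norm{R_1}_*$, and
it suffices to use $|\int a\phi\bar\omega|\lesssim\norm{\nabla\phi}^2$.
\end{proof}

\section{Estimate on $\phi_s$}\label{sec:slip}

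In this section and the next we extend the background to $t\in\R$, constant in
time for $t\le0$ and for $t\ge T$. The norms $\norm\cdot$ and $\norm\cdot_*$
now include an $L^2$ integration over $t\in\R$. Constants depend only on $\cK$
and $M$. Note that $\pa_x^j\pa_y^lU$ is bounded for $j\le5$ and $l\le3$, and
that $U$, $U_y$ and $a$ are Lipschitz in $(t,x,y)$.

Let $\cE$ be the space of functions $\phi\in L^2(\R;H^3\cap H_0^1)$ such that
$\phi_t\in L^2(\R;H^1)$, $\phi=0$ for $t<0$, and $\Delta\phi|_{y=1}=0$. Let
$\cE_s$ be the subspace on which also $\Delta\phi|_{y=0}=0$.

\begin{proposition}\label{prop:slip}
Let $\lambda$ be large. Let $F\in L^2(\R;H^{-1})$ and
$\Lambda^{1/2}\theta\in L^2(\R;H_0^1)$ vanish for $t<0$. Then there is a
unique $\phi_s\in\cE_s$ with $\cL\phi_s=F+\theta_x$, and
\begin{equation}\label{est:slip}
\norm{\nabla\Delta\phi_s}+\norm{\Lambda^{\frac12}\nabla\phi_s}
+\norm{\Lambda^{\frac38}\pa_y\phi_s|_{y=0}}
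\lesssim\norm F_*+\norm{\Lambda^{\frac12}\nabla\theta}.
\end{equation}
\end{proposition}

Let $1=\sum_KP_K$, $K=1,2,4,\dots$, be a smooth dyadic partition in the
frequency $k$ dual to $x$. The symbol of $P_K$ is supported in
$K/2\le|k|\le2K$ for $K\ge2$, and in $|k|\le2$ for $K=1$. We first treat a
single block.

\begin{lemma}\label{lem:block}
Suppose that $\phi\in\cE_s$ and $\theta$ have their frequencies in the support
of $P_K$, and that $\cL\phi=F+\theta_x$. Put $\omega=\Delta\phi$ and
\[
E^2=\lambda\norm\omega^2+\norm{\nabla\omega}^2,\qquad
D=K^{\frac12}\norm{\nabla\phi},\qquad
A=\norm F_*+K^{\frac12}\norm{\nabla\theta}.
\]
Then $E+D\lesssim A$ for large $\lambda$, uniformly in $K$.
\end{lemma}

\begin{proof}
Testing the equation with $\omega$, which vanishes on the boundary, gives
\begin{equation}\label{enstrophy}
E^2\lesssim A(E+D)+|(a\phi_x,\omega)| .
\end{equation}
A large constant $K_0\ge16$, independent of $\lambda$, will be fixed below. If
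$K\le K_0$, then $D^2+|(a\phi_x,\omega)|\lesssim K_0\lambda^{-1}E^2$, and the
lemma follows for large $\lambda$. From now on let $K>K_0$.

\step{Localization}
Take a nonzero real even function $g_0\in C_c^\infty(-1,1)$ with
$g_0(0)\neq0$, and let
\[
\chi_0(t,x)=c_K\,g_0(K^{\frac12}t)\sum_{n\in\mathbb Z}
g_0(K^{-\frac12}n)e^{inx},\qquad\norm{\chi_0}_{L^2(\R\times\T)}=1 .
\]
With $\rho=|t|+\dist(x,2\pi\mathbb Z)$, Poisson's formula gives
\begin{equation}\label{window}
\norm{\rho^i\pa_{t,x}^j\chi_0}_{L^2}\lesssim K^{\frac{j-i}2}
\qquad(i\le1,\ j\le2).
\end{equation}
For $(t_0,x_0)\in\R\times\T$ set $\chi=\chi_0(t-t_0,x-x_0)$,
$U_0=U(t_0,x_0,\cdot)$, $a_0=-U_0''$, and
\[
\omega^\sharp=\chi\omega,\qquad\phi^\sharp=\Delta^{-1}\omega^\sharp,\qquad
\theta^\sharp=\chi\theta .
\]
These three functions have frequencies in the band $K/4\le|k|\le4K$. We write
$\normm\cdot$ and $\normm\cdot_*$ for the $L^2(dt_0\,dx_0)$ norms of
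$\norm\cdot$ and $\norm\cdot_*$. By Fubini's theorem,
$\normm{\chi f}=\norm f$ for any $f$ independent of $(t_0,x_0)$. All the
averaged bounds below follow in the same way from \eqref{window}.

Since $\eps K\norm f\lesssim\norm{\nabla f}$ in the band, we have
\begin{equation}\label{loc1}
\normm{\nabla(\chi f)-\chi\nabla f}\lesssim K^{-\frac12}\norm{\nabla f}
\qquad\text{for }f=\phi,\ \omega,\ \theta .
\end{equation}
The difference $e=\phi^\sharp-\chi\phi$ solves
$\Delta e=-\eps^2(2\chi_x\phi_x+\chi_{xx}\phi)$. Hence
\[
(\eps K)^2\normm e+\eps K\normm{\nabla e}\lesssim\normm{\Delta e}
\lesssim\eps^2K^{\frac32}\norm\phi .
\]
Put
\[
g=a_0\phi^\sharp_x-\chi a\phi_x=a_0e_x+a_0\chi_x\phi+\chi(a_0-a)\phi_x .
\]
If $K_0$ is large, it follows that
\begin{equation}\label{loc2}
\normm{\nabla\phi^\sharp}\approx\norm{\nabla\phi},\qquad
\normm g\lesssim K^{\frac12}\norm\phi\lesssim D .
\end{equation}

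\step{The frozen equation}
Let $H=F+\Delta\omega-V\omega_y$, so that $\norm H_*\lesssim A+E$. Multiplying
the equation by $\chi$ gives
\begin{equation}\label{frozen}
(\lambda+\pa_t+U_0\pa_x)\omega^\sharp+a_0\phi_x^\sharp
=H^\sharp+\theta_x^\sharp,
\end{equation}
where
\[
H^\sharp=\chi H+(\chi_t+U_0\chi_x)\omega+\chi(U_0-U)\omega_x-\chi_x\theta+g .
\]
By \eqref{frozen}, $H^\sharp=\Pi H^\sharp$, where $\Pi$ is the sharp
projection on the band. For a function $m$ and a vector field $f$ we have
$m\dv f=\dv(mf)-\eps m_xf_1-m_yf_2$. Since
$\norm{\Pi\,\cdot}_*\lesssim(\eps K)^{-1}\norm\cdot$, this implies
\[
\norm{\Pi(m\dv f)}_*\lesssim\norm{(|m|+|m_y|+K^{-1}|m_x|)f}.
\]
We apply this to the first three terms of $H^\sharp$, with $f$ equal to
$\nabla\Delta^{-1}H$, $\nabla\phi$ and $\nabla\phi_x$. By \eqref{window}, the
three multipliers contribute the factors $1$, $K^{1/2}$ and $K^{-1/2}$.
Therefore
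\begin{equation}\label{loc3}
\normm{H^\sharp}_*\lesssim A+E+D .
\end{equation}

\step{Conclusion}
The Fourier transform in $(t,x)$, with dual variables $(\tau,k)$, turns
\eqref{frozen} into \eqref{ray} with
\[
\alpha=\eps|k|,\qquad c=(i\lambda-\tau)/k,\qquad R=\widehat{H^\sharp}/(ik).
\]
We integrate \eqref{half} in $(\tau,k)$ and $(t_0,x_0)$, and use \eqref{loc1},
\eqref{loc2} and \eqref{loc3}. This gives $D^2\lesssim(A+E+D)E+A^2$, that is,
\begin{equation}\label{DE}
D\lesssim A+E .
\end{equation}
Next,
\[
(a\phi_x,\omega)=\int\big[(a_0\phi_x^\sharp,\omega^\sharp)
-(g,\omega^\sharp)\big]\,dt_0\,dx_0 .
\]
The first product is real, so by Plancherel's formula it involves only
$k\im\int a_0\widehat{\phi^\sharp}\,\overline{\widehat{\omega^\sharp}}\,dy$.
Thus \eqref{stress} gives
\[
|(a\phi_x,\omega)|\lesssim\delta D^2
+C_\delta\big(K_0^{-1}(A+E+D)^2+A^2\big)+\lambda^{-\frac12}DE .
\]
Insert this and \eqref{DE} into \eqref{enstrophy}. Choosing $\delta$ small,
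then $K_0$ large, and then $\lambda$ large, we obtain $E+D\lesssim A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:slip}]
Let $\phi\in\cE_s$ be a solution, and let $\omega=\Delta\phi$. Then
$\cL P_K\phi=F_K+\pa_xP_K\theta$ with
\[
F_K=P_KF-[P_K,U]\omega_x-[P_K,a]\phi_x-\pa_y[P_K,V]\omega+[P_K,V_y]\omega .
\]
For $m\in W^{2,\infty}_x$, the usual kernel estimate gives
$K\norm{[P_K,m]f}+\norm{[P_K,m]f_x}\lesssim\norm f$. If $f$ has no frequency
comparable to $K$, the bound on $[P_K,m]f_x$ improves by a factor $K^{-1}$,
because only frequencies of $m$ of size $\gtrsim K$ contribute. Hence
$\sum_K\norm{F_K}_*^2\lesssim\norm F_*^2+\norm\omega^2$.

We sum the squares of the estimates of Lemma \ref{lem:block} and absorb
$\norm\omega^2$ for large $\lambda$. Since
$\norm{(\lambda+\eps^2D_x^2)^{1/2}\nabla\phi}\lesssim\lambda^{1/2}\norm\omega$,
this bounds the first two terms of \eqref{est:slip}. For each Fourier mode,
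$\hat\phi_y$ has zero mean in $y$, and
$\norm{\hat\omega}^2\le\norm{\nabla\hat\phi}\norm{\nabla\hat\omega}$. Thus,
with norms in $L^2(0,1)$,
\[
\Lambda^{\frac34}|\hat\phi_y(0)|^2
\lesssim\Lambda^{\frac34}\norm{\nabla\hat\phi}\norm{\hat\omega}
\le\big(\Lambda^{\frac12}\norm{\nabla\hat\phi}\big)^{\frac32}
\norm{\nabla\hat\omega}^{\frac12},
\]
which bounds the third term.

For existence, fix $\eps$. If $\lambda\gg\eps^{-1}$, the equation is a
coercive parabolic Dirichlet problem for $\omega$. So $\cL$ maps $\cE_s$ onto
the elements of $L^2(\R;H^{-1})$ which vanish for $t<0$. Estimate
\eqref{est:slip} with $\theta=0$, together with the equation, bounds the norm
of $\phi$ in $\cE_s$ by $\norm{\cL\phi}_*$, locally uniformly in $\lambda$. By
the method of continuity, $\cL$ is onto in the whole range of $\lambda$ in
which \eqref{est:slip} holds.
\end{proof}

\section{Estimate on $\phi_b$}\label{sec:bl}

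\subsection{The Airy layer}
Let
\[
A_0(\zeta)=\int_{e^{i\pi/6}\zeta}^\infty\mathrm{Ai}(s)\,ds,\qquad
b=A_0'/A_0 .
\]
We use the following known facts; see \cite{Romanov} and
\cite[Lemmas 8.1 and 8.2]{CLWZ}. There are $\delta_0,c>0$ such that $A_0$ has
no zero in $\im\zeta\le\delta_0$, and
\begin{equation}\label{romanov}
\re b(\zeta)\le-c(1+|\zeta|^{\frac12})\qquad\text{for }\im\zeta\le\delta_0 .
\end{equation}
Moreover, $b(\zeta)=-e^{i\pi/6}(e^{i\pi/6}\zeta)^{1/2}+O(|\zeta|^{-1})$ at
infinity in every sector $|\arg(e^{i\pi/6}\zeta)|\le\pi-\delta$. By Cauchy's
inequalities it follows that
\begin{equation}\label{symbol}
|b^{(j)}(\zeta)|\le C_j(1+|\zeta|)^{\frac12-j}\qquad\text{for }\im\zeta\le0 .
\end{equation}

The wall shear $\gamma(t,x)=U_y(t,x,0)$ takes its values in a compact interval
$\Gamma\subset(0,\infty)$. For the moment we regard $\gamma\in\Gamma$ as an
independent variable.

\begin{lemma}\label{lem:airy}
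Let $k\in\mathbb Z$, $\alpha=\eps|k|$, $\re Z\ge1+\alpha^2$ and
$\mu=|Z|^{1/2}+|k|^{1/3}$. There is a function $W(y)$ on $y\ge0$, holomorphic
in $Z$ and smooth in $\gamma\in\Gamma$, such that
\begin{equation}\label{airy}
\begin{gathered}
W''=(Z+i\gamma ky)W,\qquad\int_0^\infty e^{-\alpha y}W\,dy=-1,\\
|\pa_\gamma^j\pa_y^lW|\le C_{j,l}\,\mu^{1+l}e^{-c\mu y}.
\end{gathered}
\end{equation}
Replacing $(Z,k)$ by $(\bar Z,-k)$ replaces $W$ by $\overline W$.
\end{lemma}

\begin{proof}
For $k>0$ let $L=(\gamma k)^{1/3}$ and $\zeta=-iZ/L^2$. Then $\im\zeta<0$ and
$L(1+|\zeta|^{1/2})\approx\mu$. Put
\[
Y(y)=\frac{A_0(\zeta+Ly)}{A_0(\zeta)}=\exp\int_0^y\beta,\qquad
\beta(y)=Lb(\zeta+Ly).
\]
The Airy equation shows that $Y'$ solves the differential equation in
\eqref{airy}. Since
$\int_0^\ell|\zeta+s|^{1/2}ds\gtrsim\ell|\zeta|^{1/2}$, estimate
\eqref{romanov} gives $|Y|\le e^{-c\mu y}$.

Every $\gamma$-derivative of $\zeta+Ly$ is $O(|\zeta|+Ly)$, and hence is
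$O((1+|\zeta+Ly|)(1+Ly))$. By \eqref{symbol} we get
$|\pa_\gamma^j\pa_y^l\beta|\lesssim\mu^{1+l}(1+\mu y)^{j+1}$. Therefore
$|\pa_\gamma^j\pa_y^lY|\lesssim\mu^le^{-c\mu y/2}$. For $k<0$ we define $Y$ by
conjugation, and for $k=0$ we take $Y=e^{-y\sqrt Z}$. The same bounds hold.

Finally, let
\[
\mathfrak m=-\int_0^\infty e^{-\alpha y}Y'\,dy
=1-\alpha\int_0^\infty e^{-\alpha y}Y\,dy .
\]
Since $\alpha\le\mu$, we have
$|\mathfrak m|\ge1-\alpha/(\alpha+c\mu)\ge c/(1+c)$, and the
$\gamma$-derivatives of $\mathfrak m$ are bounded. We take
$W=Y'/\mathfrak m$.
\end{proof}

\subsection{The boundary corrector}

\begin{proposition}\label{prop:bl}
There is a linear map $h\mapsto\phi_b$ from $C_c^\infty((0,\infty)\times\T)$
to $\cE$ such that
\begin{align}
\norm{\Lambda^{\frac12}\nabla\phi_b}+\norm{\cL\phi_b-a\pa_x\phi_b}_*
&\lesssim\norm{\Lambda^{\frac13}h},\label{bl1}\\
\norm{\Lambda^{\frac13}(\pa_y\phi_b|_{y=0}-h)}
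&\lesssim\norm{\Lambda^{\frac16}h}.\label{bl2}
\end{align}
\end{proposition}

\begin{proof}
Take $Z=\lambda+i\tau+\alpha^2$ in Lemma \ref{lem:airy}. Then $\mu\ge\alpha$
and $\mu\gtrsim\Lambda^{1/3}$. Define real functions of $(\gamma;t,x,y)$ by
\[
\widehat{w^0}=\hat h(\tau,k)\,W,\qquad w=(1-y^2)w^0 .
\]
They vanish for $t<0$ by the Paley--Wiener theorem. By \eqref{airy},
\begin{equation}\label{moments}
\norm{y^n\pa_y^l\pa_\gamma^j\widehat{w^0}}_{L^2_y}
\lesssim\mu^{l-n+\frac12}|\hat h| .
\end{equation}

For a function $f(\gamma;t,x,y)$ write $f^\natural=f(\gamma(t,x);t,x,y)$. The
embedding $H^1(\Gamma)\subset L^\infty(\Gamma)$ and the chain rule show that
$f\mapsto f^\natural$ maps $L^2_xH^2_\gamma$ to $L^2_x$ and
$H^1_xH^2_\gamma$ to $H^1_x$. By \eqref{rule},
\begin{equation}\label{compose}
\norm{\Lambda^sf^\natural}\lesssim
\sum_{j\le2}\sup_{\gamma\in\Gamma}\norm{\Lambda^s\pa_\gamma^jf},
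\qquad0\le s\le\tfrac12 .
\end{equation}
We set $\phi_b=\Delta^{-1}w^\natural$, which belongs to $\cE$.

\step{Proof of \eqref{bl1}}
By \eqref{hardy}, \eqref{moments} and \eqref{compose},
\[
\norm{\Lambda^{\frac12}\nabla\phi_b}
\lesssim\norm{\Lambda^{\frac12}yw^\natural}
\lesssim\norm{\Lambda^{\frac12}\mu^{-\frac12}\hat h}
\lesssim\norm{\Lambda^{\frac13}h}.
\]
For fixed $\gamma$ we have
$(\lambda+\pa_t+\gamma y\pa_x-\Delta)w=2w^0+4yw_y^0$. By the chain rule,
\begin{align*}
\cL\phi_b-a\pa_x\phi_b={}&(2w^0+4yw^0_y)^\natural
+(U-\gamma y)(w_x)^\natural+V(w_y)^\natural\\
&+(\gamma_t+U\gamma_x-\eps^2\gamma_{xx})(w_\gamma)^\natural
-\eps^2\gamma_x^2(w_{\gamma\gamma})^\natural
-2\eps^2\gamma_x(w_{x\gamma})^\natural .
\end{align*}
Since $|U-\gamma y|\lesssim y^2$ and $|V|\lesssim y$, the same three estimates
give
\[
\norm{\cL\phi_b-a\pa_x\phi_b}_*\lesssim
\norm{(\mu^{-\frac12}+|k|\mu^{-\frac52}+\eps^2|k|\mu^{-\frac12})\hat h}.
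\]
The multiplier is at most $1+|k|^{1/6}+\alpha^{1/2}\lesssim\Lambda^{1/4}$.

\step{Proof of \eqref{bl2}}
Let $\Phi=\Delta^{-1}w$ at fixed $\gamma$. Green's formula gives
\[
\hat\Phi_y|_{y=0}=-\hat h\int_0^\infty G_\alpha W\,dy,\qquad
G_\alpha=\frac{\sinh\alpha(1-y)}{\sinh\alpha}(1-y^2)\mathbf 1_{y<1},
\]
where the quotient is $1-y$ if $\alpha=0$. This quotient differs from
$e^{-\alpha y}$ by $e^{-\alpha}\sinh(\alpha y)/\sinh\alpha\le y$. Hence
$|G_\alpha-e^{-\alpha y}|\le2y$, and \eqref{airy} yields
\[
|\pa_\gamma^j(\hat\Phi_y|_{y=0}-\hat h)|\lesssim\mu^{-1}|\hat h| .
\]
By \eqref{compose}, we conclude that
$\norm{\Lambda^{1/3}(\pa_y\Phi^\natural|_{y=0}-h)}\lesssim\norm h$.

It remains to compare $\Phi^\natural$ with $\phi_b$. Both vanish at $y=0,1$,
and
\[
\Delta(\Phi^\natural-\phi_b)=\eps^2\big(2\gamma_x(\Phi_{x\gamma})^\natural
+\gamma_{xx}(\Phi_\gamma)^\natural
+\gamma_x^2(\Phi_{\gamma\gamma})^\natural\big).
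\]
By \eqref{rule}, \eqref{compose}, \eqref{hardy} and \eqref{moments},
\[
\norm{\Lambda^{\frac13}\Delta(\Phi^\natural-\phi_b)}\lesssim
\sum_{j\le4}\sup_\gamma\norm{\Lambda^{\frac13}\nabla\pa_\gamma^j\Phi}
\lesssim\norm{\Lambda^{\frac16}h}.
\]
The trace inequality $\norm{\xi_y|_{y=0}}\lesssim\norm{\Delta\xi}$ on
$H^2\cap H_0^1$ completes the proof.
\end{proof}

\subsection{Existence of $h$ and completion of the proof of Theorem
\ref{thm:pri}}
We rename $e^{-\lambda t}\phi$ and $e^{-\lambda t}f$ as $\phi$ and $f$. Since
$\dv B(\Psi,\phi)=J(\Psi,\Delta\phi)+J(\phi,\Delta\Psi)$, equation \eqref{lin}
gives on $(0,T)$
\[
\cL\phi=F\stackrel{\rm def}{=}\dv f-\phi_y\Delta\Psi_x+\eps^2U_{xx}\phi_x .
\]
We extend $F$ by zero outside $(0,T)$, so that
\begin{equation}\label{F}
\norm F_*\lesssim\norm f_{0,T}+\norm{\nabla\phi}_{0,T}.
\end{equation}
Let $\phi^F\in\cE_s$ be the solution of $\cL\phi^F=F$ given by Proposition
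\ref{prop:slip}.

Let $\mathcal H$ be the space of functions $h(t,x)$ which vanish for $t<0$,
with the norm $\norm{\Lambda^{1/3}h}$. For $h$ in the dense subspace
$C_c^\infty((0,\infty)\times\T)$, write
\[
\cL\phi_b=(\cL\phi_b-a\pa_x\phi_b-a_x\phi_b)+\pa_x(a\phi_b).
\]
By Propositions \ref{prop:slip} and \ref{prop:bl} and by \eqref{rule}, there
is $\phi_s\in\cE_s$ such that $\phi[h]=\phi_b+\phi_s$ satisfies
\[
\cL\phi[h]=0,\qquad
\norm{\Lambda^{\frac12}\nabla\phi[h]}
+\norm{\Lambda^{\frac38}\pa_y\phi_s|_{y=0}}\lesssim\norm h_{\mathcal H}.
\]
Write $\pa_y\phi[h]|_{y=0}=h+\mathcal Rh$. Since $\Lambda\ge\lambda$ and
$\frac38-\frac13=\frac1{24}$, the last bound and \eqref{bl2} give
\[
\norm{\mathcal Rh}_{\mathcal H}\lesssim\lambda^{-\frac1{24}}
\norm h_{\mathcal H}.
\]
For large $\lambda$, the operator $1+\mathcal R$ thus extends to an
isomorphism of $\mathcal H$. Let
$h=-(1+\mathcal R)^{-1}\pa_y\phi^F|_{y=0}$, and take test functions
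$h_n\to h$ in $\mathcal H$. Then $\phi_n=\phi^F+\phi[h_n]\in\cE$ satisfies
\begin{equation}\label{phin}
\cL\phi_n=F,\qquad\pa_y\phi_n|_{y=0}\to0\text{ in }L^2,\qquad
\limsup_n\norm{\Lambda^{\frac12}\nabla\phi_n}\lesssim\norm F_* .
\end{equation}

We claim that $e_n=\phi_n-\phi$ tends to zero in $L^2(0,T;H^1)$. Here $\eps$
and $\lambda$ are fixed. Let $\xi$ solve the backward adjoint problem
\begin{gather*}
(\lambda-\pa_t-\Delta)\Delta\xi-\Delta J(\Psi,\xi)-\pa_x(a\xi)=\Delta e_n,\\
\xi|_{t=T}=0,\qquad(\xi,\xi_y)|_{y=0}=(\xi,\Delta\xi)|_{y=1}=0 .
\end{gather*}
This is a Stokes problem with terms of lower order. Hence
$\norm\xi_{L^2(0,T;H^3)}\le C'\norm{\nabla e_n}_{0,T}$, where $C'$ depends on
$\eps$, $\lambda$ and $T$ but not on $n$. Testing $\cL e_n=0$ with $\xi$ gives
\[
\norm{\nabla e_n}_{0,T}^2
=\int_0^T\!\!\int_\T(\pa_ye_n\,\Delta\xi)|_{y=0}\,dx\,dt,
\]
and the claim follows from \eqref{phin}. By lower semicontinuity and
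\eqref{F}, we obtain for large $\lambda$
\begin{equation}\label{gain}
\norm{\Lambda^{\frac12}\nabla\phi}_{0,T}\lesssim\norm f_{0,T}.
\end{equation}

Finally we test the weighted form of \eqref{lin} with $\phi$. The term
$J(\Psi,\nabla\phi)$ does not contribute, and
\[
J(\phi,\nabla\Psi)\cdot\nabla\phi=-U_y\phi_x\phi_y+O(|\nabla\phi|^2).
\]
By \eqref{rule},
$|(\phi_x,U_y\phi_y)|\le\norm{\Lambda^{1/2}\phi}\norm{\Lambda^{1/2}(U_y\phi_y)}
\lesssim\norm{\Lambda^{1/2}\nabla\phi}^2$ at each time. So \eqref{gain}
controls the other two terms of \eqref{est:pri}, and Theorem \ref{thm:pri} is
proved.\qed

\section{Proof of Theorems \ref{thm:limit} and \ref{thm:exist}}
\label{sec:proof}

From now on $\norm\cdot$ is again the norm of $L^2(\Omega)$. For
$\phi,\xi\in\cV$ we have
$J(\phi,\nabla\xi)=\phi_y\nabla\xi_x-\phi_x\nabla\xi_y$. The one-dimensional
Sobolev inequalities in $x$ and in $y$ give
\begin{align}
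\norm{J(\phi,\nabla\xi)}&\lesssim\norm{\Delta\phi}_1\norm{\Delta\xi}_1,
\label{P0}\\
\norm{J(\phi,\nabla\xi)}&\lesssim\eps^{-1}
\min\big\{\norm{\Delta\phi}_1\norm{\Delta\xi},\
\norm{\Delta\phi}\norm{\Delta\xi}_1\big\},\label{P1}\\
\norm{B(\Theta,\phi)}&\lesssim\norm\Theta_{W^{2,\infty}}
\big(\norm{\nabla\phi}_1+\norm{\Delta\phi}\big).\label{P2}
\end{align}

\begin{lemma}\label{lem:Hm}
Let $\Psi$ be a background, let $m\ge1$, and let
$\pa_x^i\Theta\in L^\infty(0,T;W^{2,\infty})$ for $i\le m$. Suppose that
$\phi|_{t=0}=0$ and that, for $0\le n\le m$, the function $\pa_x^n\phi$ is a
strong solution of \eqref{lin} with the force
$f_n-[\pa_x^n,B(\Theta,\cdot)]\phi$. Then
\[
\sup_{[0,T]}\norm{\nabla\phi}_m+\norm{\Delta\phi}_{m,T}
\le C\sum_{n\le m}\norm{f_n}_{0,T},
\]
where $C$ depends only on $\cK$, $M$, $m$, the bounds on $\Theta$, and an
upper bound for $T$.
\end{lemma}

\begin{proof}
We give all functions the weight $e^{-\lambda t}$, and let
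\[
A_n=\sup_{[0,T]}\norm{\nabla\pa_x^n\phi}
+\lambda^{\frac12}\norm{\nabla\pa_x^n\phi}_{0,T}
+\norm{\Delta\pa_x^n\phi}_{0,T}.
\]
Since $\norm{J(\phi,\nabla\Psi)}\lesssim\norm{\nabla\phi}_1$, testing with
$\phi$ gives $A_0\lesssim\norm{f_0}_{0,T}+\norm{\nabla\phi}_{1,T}$. For
$n\ge1$ the function $\pa_x^n\phi$ vanishes at $y=1$. So Theorem
\ref{thm:pri} and \eqref{P2} give
\[
A_n\lesssim\norm{f_n}_{0,T}+\norm{\nabla\phi}_{m,T}+A_0+\dots+A_{n-1}.
\]
By induction,
$\sum A_n\lesssim\sum\norm{f_n}_{0,T}+\lambda^{-1/2}\sum A_n$. We fix
$\lambda$ large and remove the weight.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}
Since $u\in\cX_T$, the map $(t,x)\mapsto u(t,x,\cdot)$ is continuous into
$C^2$ and bounded in $W^{3,\infty}$. Hence $\Psi=\int_0^yu\,dy'$ is a
background. By \eqref{HNS},
\[
(\pa_t-\Delta)\nabla\Psi+J(\Psi,\nabla\Psi)-(0,G)
\equiv(\eps q,\,-\eps^2u_{xx}),
\]
where $q=(\pa_t-\Delta)\Psi_x+J(\Psi,\Psi_x)$ is bounded in $H^{3,0}$. For
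$\xi\in\cV$ we have $(\eps q,\eps\xi_x)=-\eps^2(\int_y^1q_x\,dy',\xi_y)$.
Therefore $\phi=\psi^\eps-\Psi$ solves \eqref{lin} with
\[
f=\eps^2\Big(0,\ u_{xx}+\int_y^1q_x\,dy'\Big)-J(\phi,\nabla\phi),
\qquad\norm{\Delta\phi(0)}_3=d_\eps .
\]

For $t\le T$ let
\[
X(t)=\sup_{[0,t]}\big(\norm{\nabla\phi}_2+\norm{\Delta\phi}_1\big)
+\norm{\Delta\phi}_{2,t}.
\]
This function is continuous, and $X(0)\lesssim d_\eps$. By \eqref{P1} and
Leibniz' rule,
\[
\norm f_{2,t}\lesssim\eps^2+\eps^{-1}X(t)^2 .
\]

Let $\phi^0$ solve $(\pa_t-\Delta)\nabla\phi^0\equiv0$ with
$\phi^0(0)=\phi(0)$. By \eqref{St1} and \eqref{P2}, we have
$\norm{\Delta\phi^0}_3+\norm{B(\Psi,\phi^0)}_2\lesssim d_\eps$ at all times.
Lemma \ref{lem:Hm}, applied to $\phi-\phi^0$ with $m=2$ and $\Theta=\Psi$,
gives
\[
\sup_{[0,t]}\norm{\nabla\phi}_2+\norm{\Delta\phi}_{2,t}
\lesssim d_\eps+\norm f_{2,t}.
\]
Using \eqref{St1} and \eqref{P2} once more, we get
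\[
\sup_{[0,t]}\norm{\Delta\phi}_1\lesssim d_\eps+\norm{f-B(\Psi,\phi)}_{1,t}
\lesssim d_\eps+\norm f_{2,t}.
\]
Altogether, $X\le C(\eps^2+d_\eps)+C\eps^{-1}X^2$ on $[0,T]$. Since
$\eps^2+d_\eps\le2c_0\eps$, continuity gives $X(T)\le2C(\eps^2+d_\eps)$ if
$c_0$ is small. This implies \eqref{rate}, because
$(u^\eps-u,v^\eps-v)=(\phi_y,-\phi_x)$.\qed

\subsection{Proof of Theorem \ref{thm:exist}}
We first check that stability is an open condition.

\begin{lemma}\label{lem:open}
Let $\cK$ be a stable family and let $M_1>0$. If $\delta$ is small, then
\[
\cK'=\{U:\ \norm U_{W^{3,\infty}}\le M_1,\ U(0)=U'(1)=0,\
\dist_{C^2}(U,\cK)\le\delta\}
\]
is a stable family.
\end{lemma}

\begin{proof}
Compactness is clear, and (S1) follows from the argument for \eqref{shape}.
Suppose that (S2) fails for profiles $U_n\to U\in\cK$, at points $y_n\to y_*$.
Then $a(y_*)=0$, so $y_*<1$. There are $f_n\in H_0^1$ with $\norm{f_n'}=1$ and
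$\int a_n|f_n|^2/(U_n-U_n(y_n))\ge1$. The potentials are uniformly bounded and
converge almost everywhere. A weak limit $f$ of the $f_n$ therefore satisfies
$\int a|f|^2/(U-U(y_*))\ge1\ge\norm{f'}^2$, contrary to (S2).
\end{proof}

\step{The regularized problem}
Let
\[
u^a=u_0+tu_1+\tfrac12t^2u_2,\qquad\Theta=\int_0^yu^a\,dy',\qquad
R=\mathcal N(u^a)-\pa_tu^a .
\]
The functions $u^a$ and $R$ are polynomials in $t$, with coefficients in
$H^{14,4}$ and $H^{13,2}$ respectively, and $R$ is divisible by $t^2$. By
compatibility, $\Theta(t)\in\cV$ and $\pa_yu^a|_{y=1}=0$. For $0<\eps\le1$,
let $\phi$ be the strong solution of
\begin{equation}\label{reg}
(\pa_t-\Delta)\nabla\phi\equiv f\stackrel{\rm def}{=}
(0,R)-B(\Theta,\phi)-J(\phi,\nabla\phi),\qquad\phi|_{t=0}=0 .
\end{equation}
The extension of $R$ by zero to $t<0$ is locally $H^2$ in time. Thus, for
$j\le2$ and $n\le11$, the functions $\pa_t^j\pa_x^n\phi$ are strong solutions
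of the differentiated equations with zero initial values.

For $T\le1$ and $j=0,1,2$, put
\[
X_j=\norm{\Delta\pa_t^j\phi}_{11-2j,T},\qquad
Y_j=\sup_{[0,T]}\norm{\Delta\pa_t^j\phi}_{10-2j}
+\norm{\nabla\pa_t^{j+1}\phi}_{10-2j,T},
\]
and $Z(T)=\sum_j(X_j+Y_j)$. This function is continuous, and $Z(0)=0$. We
shall show that there are $z_0\in(0,1]$ and $C$, independent of $\eps$, such
that
\begin{equation}\label{boot}
T\le z_0\ \text{ and }\ Z(T)\le z_0\quad\Longrightarrow\quad
Z(T)\le CT^{\frac12}.
\end{equation}

\step{Time derivatives}
Expand $\pa_t^j\pa_x^nf$ for $2j+n\le10$. In each quadratic term, one factor
$\pa_t^{j'}\pa_x^{n'}\phi$ has $2j'+n'\le5$, and we bound it uniformly in time
by $Z\le1$. By \eqref{P0} and \eqref{P2},
\[
\norm{\pa_t^jf}_{10-2j,T}\lesssim T^{\frac12}+X_0+\dots+X_j .
\]
Then \eqref{St1} and \eqref{St0} give
\begin{align*}
Y_j&\lesssim T^{\frac12}+X_0+\dots+X_j&&(j=0,1,2),\\
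X_j^2&\lesssim(T^{\frac12}+X_0+\dots+X_j)\,Y_{j-1}&&(j=1,2).
\end{align*}
Estimating $Y_0,X_1,Y_1,X_2,Y_2$ in this order, we obtain
\begin{equation}\label{ZX}
Z\lesssim T^{\frac12}+X_0 .
\end{equation}

\step{Normal derivatives}
Let $\Psi=\Theta+\phi$ and $\omega=\Delta\phi$. The divergence of \eqref{reg}
is
\begin{equation}\label{vort}
\omega_{yy}=\omega_t-\eps^2\omega_{xx}+J(\Psi,\omega)
+J(\phi,\Delta\Theta)-R_y .
\end{equation}
By the definition of $Z$, we have
$\norm\phi_{H^{10,2}}+\norm{\phi_t}_{H^{8,2}}\lesssim Z$ at each time. So
\eqref{vort} gives $\norm{\omega_{yy}}_8\lesssim Z+T+\norm{\omega_y}_8$. By
interpolation in $y$, $\norm\omega_{H^{8,2}}\lesssim Z+T$.

In the same way, the time derivative of \eqref{vort} gives
$\norm{\omega_{tyy}}_6\lesssim Z+T+\norm{\omega_{ty}}_6$, and hence
$\norm{\omega_t}_{H^{6,2}}\lesssim Z+T$. The right-hand side of \eqref{vort}
is now controlled in the algebra $H^{6,1}$, so
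$\norm\omega_{H^{6,3}}\lesssim Z+T$. Repeated use of
$\phi_{yy}=\omega-\eps^2\phi_{xx}$ finally yields
\begin{equation}\label{normal}
\norm{\phi_y}_{\cX_T}\lesssim Z+T .
\end{equation}
Also $\Psi_y|_{y=0}=0$ and $\Psi_{yy}|_{y=1}=\omega|_{y=1}=0$. If $z_0$ is
small, Lemma \ref{lem:open} shows that $\Psi$ is a background on $[0,T]$, with
a stable family $\cK'$ and a bound $M$ which do not depend on $\eps$.

\step{Tangential derivatives}
Apply $\pa_x^n$ to \eqref{reg} for $n\le11$. The hypotheses of Lemma
\ref{lem:Hm} hold with the background $\Psi$ and
\[
f_n=(0,\pa_x^nR)-\pa_x^nJ(\phi,\nabla\phi)+B(\phi,\pa_x^n\phi).
\]
For $n\ge1$ the two extreme terms of Leibniz' formula cancel. In all cases,
the quadratic part of $f_n$ consists of terms
$J(\pa_x^i\phi,\nabla\pa_x^l\phi)$ with $\max(i,l)\le10$ and $\min(i,l)\le5$.
By \eqref{P0} and Lemma \ref{lem:Hm},
\[
X_0\lesssim T^{\frac12}+ZX_0 .
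\]
Together with \eqref{ZX}, this proves \eqref{boot} for small $z_0$.

\step{Existence}
By \eqref{boot} and continuity, there is $T>0$ such that $Z(T)\le z_0$ for all
$\eps$. By \eqref{normal}, the functions $\Psi_y$ are bounded in $\cX_T$.
Along a sequence $\eps\to0$, they converge in $C([0,T];H^{5,3})$ to some
$u\in\cX_T$. This limit has the right initial and boundary values, satisfies
$\mathbb Pu=u$, and has its profiles in $\cK'$.

We pass to the limit in \eqref{reg}, tested with a fixed $\xi\in\cV$. The
first component contributes $O(\eps^2)$, and the functions $\xi_y$ are dense
in the range of $\mathbb P$. We find
\[
\pa_t(u-u^a)=\mathcal N(u)-\mathcal N(u^a)+R,
\]
that is, $\pa_tu=\mathcal N(u)$. The convergence statement is Theorem
\ref{thm:limit} with $d_\eps=0$.

\step{Uniqueness}
Let $\tilde u\in\cX_T$ be another solution, equal to $u$ up to a time
$t_1<T$. By Lemma \ref{lem:open}, its profiles are stable on some interval
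$[t_1,t_2]$ with $t_2>t_1$. By Theorem \ref{thm:limit}, both $u$ and
$\tilde u$ are the limit on $[t_1,t_2]$ of the solutions of \eqref{NS} issued
from their common value at $t_1$. They therefore agree on $[t_1,t_2]$, and
hence on $[0,T]$.\qed

\begin{thebibliography}{99}

\bibitem{AH1} Y.~Almog and B.~Helffer.
On the stability of laminar flows between plates.
{\em Arch. Ration. Mech. Anal.}, 241:1281--1401, 2021.

\bibitem{AH2} Y.~Almog and B.~Helffer.
Stability of laminar monotone shear flows in a channel for high Reynolds
number. arXiv:2507.19106, 2025.

\bibitem{Brenier} Y.~Brenier.
Remarks on the derivation of the hydrostatic Euler equations.
{\em Bull. Sci. Math.}, 127:585--595, 2003.

\bibitem{CLWZ} Q.~Chen, T.~Li, D.~Wei, and Z.~Zhang.
Transition threshold for the 2-D Couette flow in a finite channel.
{\em Arch. Ration. Mech. Anal.}, 238:125--183, 2020. arXiv:1808.08736.

\bibitem{CWZ} Q.~Chen, D.~Wei, and Z.~Zhang.
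Linear inviscid damping and enhanced dissipation for monotone shear flows.
{\em Comm. Math. Phys.}, 400:215--276, 2023.

\bibitem{GIM} D.~G\'erard-Varet, S.~Iyer, and Y.~Maekawa.
Improved well-posedness for the triple-deck and related models via concavity.
{\em J. Math. Fluid Mech.}, 25(3):Paper No.~69, 2023.

\bibitem{GMM} D.~G\'erard-Varet, Y.~Maekawa, and N.~Masmoudi.
Optimal Prandtl expansion around a concave boundary layer.
{\em Anal. PDE}, 17(9):3125--3187, 2024.

\bibitem{GMV} D.~G\'erard-Varet, N.~Masmoudi, and V.~Vicol.
Well-posedness of the hydrostatic Navier--Stokes equations.
{\em Anal. PDE}, 13(5):1417--1455, 2020.

\bibitem{Grenier} E.~Grenier.
On the derivation of homogeneous hydrostatic equations.
{\em M2AN Math. Model. Numer. Anal.}, 33:965--970, 1999.

\bibitem{GGN} E.~Grenier, Y.~Guo, and T.~Nguyen.
Spectral instability of general symmetric shear flows in a two-dimensional
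channel. {\em Adv. Math.}, 292:52--110, 2016.

\bibitem{HR} D.~Han-Kwan and F.~Rousset.
Quasineutral limit for Vlasov--Poisson with Penrose stable data.
{\em Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 49:1445--1495, 2016.

\bibitem{LX} W.-X.~Li and Z.~Xu.
Gevrey well-posedness of the hydrostatic MHD-wave system.
arXiv preprint, December 2025.

\bibitem{Lin} Z.~Lin.
Instability of some ideal plane flows.
{\em SIAM J. Math. Anal.}, 35:318--356, 2003.

\bibitem{MW} N.~Masmoudi and T.~K.~Wong.
On the $H^s$ theory of hydrostatic Euler equations.
{\em Arch. Ration. Mech. Anal.}, 204:231--271, 2012.

\bibitem{PZZ} M.~Paicu, P.~Zhang, and Z.~Zhang.
On the hydrostatic approximation of the Navier--Stokes equations in a thin
strip. {\em Adv. Math.}, 372:107293, 2020.

\bibitem{Renardy} M.~Renardy.
Ill-posedness of the hydrostatic Euler and Navier--Stokes equations.
{\em Arch. Ration. Mech. Anal.}, 194(3):877--886, 2009.

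\bibitem{Romanov} V.~A.~Romanov.
Stability of plane-parallel Couette flow.
{\em Funct. Anal. Appl.}, 7:137--146, 1973.

\bibitem{RS} M.~N.~Rosenbluth and A.~Simon.
Necessary and sufficient condition for the stability of plane parallel
inviscid flow. {\em Phys. Fluids}, 7:557--558, 1964.

\bibitem{Temam} R.~Temam.
{\em Navier--Stokes Equations: Theory and Numerical Analysis}.
AMS Chelsea Publishing, Providence, RI, 2001.

\bibitem{WW} C.~Wang and Y.~Wang.
Optimal Gevrey stability of hydrostatic approximation for the Navier--Stokes
equations in a thin domain.
{\em J. Inst. Math. Jussieu}, 23(4):1521--1566, 2024.

\bibitem{WWZ} C.~Wang, Y.~Wang, and Z.~Zhang.
Gevrey stability of hydrostatic approximate for the Navier--Stokes equations
in a thin domain. {\em Nonlinearity}, 34:7185--7226, 2021.

\bibitem{WZZ} D.~Wei, Z.~Zhang, and W.~Zhao.
Linear inviscid damping and vorticity depletion for shear flows.
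{\em Ann. PDE}, 5:Paper No.~3, 2019.

\end{thebibliography}

\end{document}
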